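\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Cr}{\operatorname{Cr}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbD}{\mathbb D}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\Int}{\mathrm{int}}

\title[Local Connectivity at Typical Siegel Boundaries]{Local Connectivity of Polynomial Julia Sets at Siegel Boundaries for Almost Every Rotation Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

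\begin{abstract}
For almost every rotation number $\rho$, we show that every connected polynomial Julia set is locally connected at the boundary of each Siegel disk of rotation number $\rho$, and that such a disk carries no hedgehog. There is no restriction on the degree or on the critical orbits. For rotation numbers of bounded type, these are theorems of J.~Yang.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the topology of a polynomial Julia set near the boundary of a rotation domain. Let $f$ be a polynomial of degree $d\ge2$. Its \emph{filled Julia set} $K_f$ consists of the points with bounded orbits, and its \emph{Julia set} is $J_f:=\partial K_f$. We say that $J_f$ is \emph{locally connected at $x$} if $x$ has a basis of connected open neighborhoods in $J_f$.

Suppose that $f$ has a periodic \emph{Siegel disk} $\Delta_f$. After passing to an iterate and translating, we may assume that $\Delta_f$ is fixed and centered at $0$. Thus there is a conformal map $\phi:(\bbD,0)\to(\Delta_f,0)$ with
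$$
f(\phi(\zeta))=\phi(e^{2\pi i\rho}\zeta).
$$
Expand the \emph{rotation number} as a continued fraction $\rho=[a_1,a_2,\ldots]$. It is of \emph{bounded type} if $\sup a_n<\infty$. For $\delta>0$, let
$$
\mathcal A_\delta:=\{\rho \mid \log a_n=O(n^\delta)\}.
$$
The numbers of bounded type form a null set. The class $\mathcal A_\delta$ contains them and has full measure, since $a_n=O(n^2)$ for almost every $\rho$.

As in \cite{Y}, a \emph{Siegel continuum} is a compact connected subset of $\bbC$ which contains $\overline{\Delta_f}$ and is mapped bijectively to itself by $f$. It is a \emph{Siegel hedgehog} if it is larger than $\overline{\Delta_f}$.

We prove that the following two statements hold for a universal constant $\delta>0$.

\begin{thma}[Local connectivity at typical Siegel boundaries]
Let $f$ be a polynomial of degree $d\ge2$ whose Julia set is connected, and let $\Delta_f$ be a Siegel disk with rotation number in $\mathcal A_\delta$. Then $J_f$ is locally connected at each point of $\partial\Delta_f$.
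\end{thma}

\begin{thmb}[No hedgehogs for typical rotation numbers]
A Siegel disk of a polynomial of degree $d\geq 2$ with rotation number in $\mathcal A_\delta$ is not contained in a Siegel hedgehog.
\end{thmb}

Some arithmetic condition is needed in both theorems, since there are quadratic Siegel disks surrounded by hairy Jordan curves \cite{Ch}. Theorem A cannot be extended to the whole Julia set, since $f$ may have a Cremer point elsewhere.

\subsection{Background}

Petersen \cite{Pe} proved that a quadratic polynomial with a fixed Siegel disk of bounded type has a locally connected Julia set, and Yampolsky \cite{Ya} gave a second proof using complex bounds. Trans-quasiconformal surgery extends this to a set of full measure.

\begin{thm}[Petersen--Zakeri \cite{PZ}]
If $\rho\in\mathcal A_{1/2}$, then the Julia set of $e^{2\pi i\rho}z+z^2$ is locally connected.
\end{thm}

In higher degree there are further critical points, whose orbits may accumulate on $\partial\Delta_f$ in an uncontrolled way. Yang overcame this difficulty with puzzles and the Kahn--Lyubich Covering Lemma.

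\begin{thm}[Yang \cite{Y}]\label{yang}
The conclusions of Theorems A and B hold if $\rho$ is of bounded type.
\end{thm}

For bounded type, Drach--Yang \cite{DY} have since proved rigidity for a large class of Siegel polynomials. Wang--Yang--Zhang--Zhang \cite{WYZZ} proved local connectivity for rational maps with bounded type Siegel disks, under restrictions on the critical orbits.

For unbounded type, the pseudo-Siegel bounds of Dudko--Lyubich \cite{DL} and the bounds on bubbles of Dudko--Lim \cite{DLi} apply to all rotation numbers in the quadratic family. Dudko--Luo--Zhang \cite{DLZ} extended the former to polynomials with all finite critical points on the Siegel boundary, and to their limits. For arbitrary polynomials, the boundary itself is described by the following result.

\begin{thm}[Zhang \cite{Zh2}]\label{zhang}
If $\rho\in\mathcal A_{1/2}$, then $\partial\Delta_f$ is a Jordan curve through a critical point.
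\end{thm}

As Zhang points out, the area estimate needed for the surgery of \cite{PZ} is not known when there are free critical points. To our knowledge, Theorem \ref{yang} has not previously been extended to any rotation number of unbounded type without conditions on the critical orbits. We do not reach the exponent $1/2$, so our results are new only for $d\geq3$. We do not use Theorem \ref{zhang}, because we need a quantitative form of it, which we prove directly on the smaller class $\mathcal A_\delta$.

\subsection{Strategy of proof}

Each invariant curve in $\Delta_f$ can be modeled by a Blaschke product. We bound the quasisymmetry constant of the model by a polynomial in the relevant coefficients $a_n$. Using earthquakes, we then find a quasiconformal extension whose dilatation is a power of the \emph{logarithm} of that constant (Section \ref{sec:apriori}). Consequently, at scale $e^{-t}$ the Siegel boundary looks like a quasicircle whose dilatation is a small power of $t$ (Section \ref{sec:model}). No area estimate is needed.

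Next, we show that small sets remain small when they are pulled back along $\partial\Delta_f$ (Section \ref{sec:geometry}). The harmonic measure of an arc suffers only a bounded number of losses during one return, and a critical point produces a gain that outweighs them. The argument is local, so the free critical points play no role in it.

This stability yields short arcs in $J_f$ from $\partial\Delta_f$ to landing points of rays. A length--area estimate joins two of them into a small crosscut (Section \ref{sec:puzzle}), and stability carries the crosscut to the rest of the boundary (Section \ref{sec:spread}). Theorem B follows in Section \ref{sec:hedgehog}.

\section{A Priori Bounds for Blaschke Circle Maps}\label{sec:apriori}

Let $p_n/q_n=[a_1,\ldots,a_n]$, with $p_0/q_0=0/1$. Put $\ell_n:=|q_n\rho-p_n|$, $\ell_{-1}:=1$ and $Q_n:=q_n+q_{n+1}$. Recall that
$$
2\ell_{n+2}\le\ell_n\le(a_{n+2}+1)\ell_{n+1}.
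$$
We often use two facts about the rotation by $\rho$ on $\bbR/\bbZ$. Any $q_{n+1}$ consecutive points of an orbit are $\ell_n$-separated. Any $Q_n$ consecutive points meet every closed arc of length $\ell_n$.

\subsection{Real bounds}

Consider a Blaschke product
\begin{equation}\label{eq:blaschke}
F(z)=\lambda z^d\prod_{k=1}^{d-1}\frac{1-\overline{b_k}z}{z-b_k},
\qquad |\lambda|=1,\quad |b_k|<1,
\end{equation}
that restricts to a diffeomorphism of $\partial\bbD$ with rotation number $\rho$. Let $g:\bbR\to\bbR$ be its lift, and let $\psi$ be an increasing homeomorphism with
$$
\psi(x+1)=\psi(x)+1\qquad\text{and}\qquad\psi(x+\rho)=g(\psi(x)).
$$
We call $\psi$ \emph{$M$-quasisymmetric} if
\begin{equation}\label{eq:qs}
\frac1M\le\frac{\psi(x+s)-\psi(x)}{\psi(x)-\psi(x-s)}\le M
\end{equation}
for all $x\in\bbR$ and $s>0$. In this subsection, constants $C$ depend only on $d$.

\begin{thm}[Polynomial quasisymmetry]\label{real}
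Suppose that $\psi$ extends univalently to $\{|\Im z|<\eta\}$. Choose $N\ge2$ with $\ell_N\le\eta/2$, and let $A:=1+\max\{a_1,\ldots,a_{N+1}\}$. Then $\psi$ and $\psi^{-1}$ are $(NA)^C$-quasisymmetric.
\end{thm}

The first two lemmas are the uniform estimates of \'Swi\k atek and Herman \cite{Sw,He}. We include their short proofs. For $x_1<x_2<x_3<x_4$, let
$$
\Cr(x_1,x_2,x_3,x_4):=\frac{(x_2-x_1)(x_4-x_3)}{(x_3-x_1)(x_4-x_2)}.
$$

\begin{lem}\label{swiatek}
There is a set $W\subset\bbR/\bbZ$ of at most $d-1$ points such that for each interval $I$ with $|I|\le4$,
\begin{equation}\label{eq:markov}
\sup_I g'\le C\frac{|g(I)|}{|I|},\qquad
\sup_I|g''|\le C\frac{|g(I)|}{|I|^2}\min\left\{1,\frac{|I|}{\dist(I,W)}\right\}.
\end{equation}
Moreover, if the intervals spanned by quadruples $\mathbf x_1,\ldots,\mathbf x_l$ cover each point of $\bbR/\bbZ$ at most $m$ times, then
\begin{equation}\label{eq:swiatek}
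\prod_j\frac{\Cr(g(\mathbf x_j))}{\Cr(\mathbf x_j)}\le C^m.
\end{equation}
\end{lem}

\begin{proof}
We have $g'(x)=d-\sum_k(1-|b_k|^2)/|e^{2\pi ix}-b_k|^2>0$. Hence $|b_k|\le(d-1)/(d+1)$. By the Fej\'er--Riesz theorem,
$$
g'(x)=u(x)\prod_{k=1}^{d-1}|e^{2\pi ix}-w_k|^2,
\qquad w_k=(1-\beta_k)e^{2\pi i\alpha_k},\quad 0<\beta_k\le1,
$$
where $u$ is a constant multiple of $\prod|e^{2\pi ix}-b_k|^{-2}$. Since $g'$ has mean $1$, the $C^2$ norm of $\log u$ is at most $C$. Let $W:=\{\alpha_k\}$. Then $|g''(x)/g'(x)|\le C/\dist(x,W)$. Together with the equivalence of norms and Markov's inequality for polynomials of bounded degree, this gives \eqref{eq:markov}.

The first inequality in \eqref{eq:markov} bounds each factor in \eqref{eq:swiatek} by $C$. The second derivative of $\log|e^{2\pi ix}-w_k|^2$ is at most $C\beta_k^{-2}$, and is nonpositive outside the $\beta_k$-neighborhood $B_k$ of $\alpha_k$. So the Schwarzian derivative satisfies
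$$
Sg\le(\log g')''\le\sigma^2,\qquad\text{where}\quad
\sigma:=C+C\sum_k\beta_k^{-1}\mathbf 1_{B_k}.
$$
Note that $\int_0^1\sigma\le C$. With at most $Cm$ exceptions, $\sigma$ is constant on the interval $T$ spanned by $\mathbf x_j$, and $\sigma|T|\le1$. On such an interval, $g$ is the map $\tan(\sigma(x-x_0)/\sqrt2)$, with $x_0\in T$, followed by a map of nonpositive Schwarzian. The latter does not increase $\Cr$. So the corresponding factor is at most $\exp(C\int_T\sigma)$, and \eqref{eq:swiatek} follows.
\end{proof}

\begin{lem}\label{herman}
For every $n$, the inequality \eqref{eq:qs} holds with $s=\ell_n$ and $M=C$.
\end{lem}

\begin{proof}
We may assume $n\ge0$. Put $\ell:=\ell_n$, $D(x):=\psi(x+\ell)-\psi(x)$ and
$$
X(x):=\Cr\big(\psi(x-\ell),\psi(x),\psi(x+\ell),\psi(x+2\ell)\big).
$$
A lower bound on $X(x)$ is equivalent to a lower bound on both ratios $D(x\pm\ell)/D(x)$. By \eqref{eq:swiatek},
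\begin{equation}\label{eq:X}
X(x+j\rho)\le CX(x)\qquad\text{for}\quad 0\le j\le10q_{n+1}.
\end{equation}
Let $x_0$ minimize $D$, so that $X(x_0)\ge1/4$. Then $X\ge1/C$ at the points $x_0-kq_n\rho$, $0\le k\le10$, which form a progression of step $\pm\ell$ modulo $1$. Hence $D(x_0)\le D\le CD(x_0)$ on the interval that they span, and $X\ge1/C$ on a subinterval of length $\ell$. Every orbit enters this subinterval within $Q_n$ steps. By \eqref{eq:X}, $X\ge1/C$ everywhere.
\end{proof}

The next lemma is a crude substitute for Yoccoz's estimate on almost parabolic maps (see \cite{PZ}). It does not require a critical point on the circle.

\begin{lem}\label{saddle}
If $-1\le n<N$ and $\ell_{n+1}\le s\le\ell_n$, then \eqref{eq:qs} holds with $M=CNA^3$.
\end{lem}

\begin{proof}
Keep the notation $\ell$ and $D$, and put $q:=q_{n+1}$. Apply \eqref{eq:swiatek} to the orbit of $(\psi(x),\psi(x)+\eps,\psi(x+\ell),\psi(x+2\ell))$ and let $\eps\to0$. By Lemma \ref{herman},
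\begin{equation}\label{eq:der}
(g^j)'(\psi(x))\le C\,D(x+j\rho)/D(x)\qquad\text{for}\quad0\le j\le q.
\end{equation}
Fix $x$, and let $I_0:=\psi([x-2\ell,x+2\ell])$ and $I_j:=g^j(I_0)$. For $j\le q$ these intervals have bounded overlap, and $|I_q|\le C|I_0|$. Applying Lemma \ref{herman} at most $A$ times on each level, we also get $|I_j|\ge m:=C^{-NA}$. Now
$$
(g^q)''=\sum_{j<q}(g''\circ g^j)\cdot((g^j)')^2\cdot((g^{q-j-1})'\circ g^{j+1}).
$$
So \eqref{eq:markov} and \eqref{eq:der} give, on $I_0$,
$$
|(g^q)''|\le\frac C{|I_0|}\sum_{j<q}\min\left\{1,\frac{|I_j|}{\dist(I_j,W)}\right\}
\le\frac C{|I_0|}\int_0^1\frac{dy}{\dist(y,W)+m}\le B,
$$
where $B:=CNA/|I_0|$.

Consider the positive function $v(y):=|g^q(y)-p_{n+1}-y|$. We claim that $v(y)\ge|I_0|/(CNA^3)$ for $y\in\psi([x-\ell,x+\ell])$. Let $h:=(v(y)/B)^{1/2}$. If $[y-h,y+h]\not\subset I_0$, then $h\ge|I_0|/C$ and the claim holds. Otherwise, for $|u|\le h$,
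$$
v(y+u)\le v(y+u)+v(y-u)\le2v(y)+Bh^2=3v(y).
$$
An orbit of $g^q-p_{n+1}$ crosses $I_0$ in at most $4A+1$ steps. Hence $2h\le3(4A+1)v(y)$, which proves the claim. Both the numerator and the denominator of \eqref{eq:qs} lie between such a value of $v$ and $|I_0|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{real}]
Call a scale $s$ \emph{good} if \eqref{eq:qs} holds for all $x$ with $M=C$. All $s\ge1$ are good by periodicity, all $s\le\eta/2$ by the Koebe theorem, and all $\ell_n$ by Lemma \ref{herman}. Lemma \ref{saddle} covers the other scales, which proves the statement for $\psi$.

Every interval $[s,As]$ contains a good scale, and doubling a good scale $s$ multiplies $|\psi(x\pm s)-\psi(x)|$ by at least $1+1/C$. So if $s\ge(2A)^{k+1}s'$, then
$$
|\psi(x\pm s)-\psi(x)|\ge C^{-1}(1+1/C)^k\,|\psi(x\mp s')-\psi(x)|.
$$
Therefore adjacent intervals whose images have equal length have ratio at most $A^C$.
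\end{proof}

\subsection{Quasiconformal extensions}

The classical bounds for the Beurling--Ahlfors extension are polynomial in $M$, which is too weak for us.

\begin{thm}[Logarithmic extension]\label{extension}
Let $h$ be a circle homeomorphism such that the lifts of $h$ and $h^{-1}$ are $M$-quasisymmetric, where $M\ge3$. Then $h$ extends to a $C(\log M)^6$-quasiconformal self-map of $\bbD$ fixing $0$, with $C$ universal.
\end{thm}

The proof compares an earthquake with a small grafting, an idea from the theory of complex earthquakes \cite{Mc,EMM}. We use the following results. The \emph{norm} of a measured geodesic lamination is the supremum of the masses of geodesic segments of unit length.

\begin{enumerate}[(E1)]
\item (Thurston \cite{Th}.) Every orientation-preserving circle homeomorphism $h$ is the boundary map of a left earthquake. That is, there is a geodesic lamination, and an isometry $h_S$ for each stratum $S$ (leaf or gap), which agrees with $h$ on the ideal boundary of $S$. Each comparison map $h_S^{-1}h_{S'}$ is a translation to the left, possibly trivial, along an axis that weakly separates $S$ from $S'$. Translation lengths are superadditive along a chain of strata. The inverse is a right earthquake.
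\item (Epstein--Marden--Markovic \cite[Theorem 4.2]{EMM}.) A hyperbolic plane in $\mathbb H^3$ that is bent along a measured lamination of norm at most $1/2$ is embedded, and is the dome of a Jordan domain $\Omega$.
\item (Sullivan, Epstein--Marden \cite{EM}.) There is a $K_0$-quasiconformal map from this dome to $\Omega$ that extends to the identity of $\partial\Omega$. The constant $K_0$ is universal.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{extension}]
\emph{Step 1: nearby strata} (compare \cite{GHL}). Consider the cross-ratio $|x_1-x_2||x_3-x_4|/(|x_2-x_3||x_4-x_1|)$ of four points on the circle. If it is at least $1/9$, then the cross-ratio of their $h$-images is at least $M^{-C}$. Indeed, up to powers and constants, the cross-ratio is equivalent to the smaller factor of its numerator divided by the smaller factor of its denominator. Any two such factors share a point, so quasisymmetry applies.

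Let $S,S'$ be strata at distance at most $c_0$, a small universal constant. Choose upper half-plane coordinates in which $h_S=\mathrm{id}$, $h_{S'}(z)=e^\tau z$, and both strata come within $c_0$ of $i$. The boundary leaves of $S$ and $S'$ that face each other have endpoints
$$
x_1\le-2,\quad-\tfrac12\le x_2\le0
\qquad\text{and}\qquad 0\le y_1\le\tfrac12,\quad y_2\ge2.
$$
Since all comparison maps translate to the left, $h(-1)\ge-1$ and $h(1)\ge e^\tau$. The quadruple $(-1,x_2,1,y_2)$ has cross-ratio at least $1/9$, and its image has cross-ratio at most $e^{-\tau}$. Hence $\tau\le V:=C\log M$. The same argument for $h^{-1}$ shows that $\tau\le V$ whenever the images of $S$ and $S'$ are within $c_0$.

\emph{Step 2: finite approximation.} Take finitely many strata. For any three of them, none separating the other two, add the gap that lies between them. Then add finitely many more, so that neighboring members of the collection are within $c_0$ of each other. The neighboring pairs form a tree, and the axes of their comparison maps do not cross. These axes, weighted by the translation lengths, define a finite earthquake that agrees with $h$ on the ideal boundaries of the chosen strata.

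Each weight is at most $V$. Suppose a segment of length $c_0$ crosses several axes. It meets the chosen strata between them, so by Step 1 and superadditivity, the weights other than the first and last have sum at most $V$. Thus the finite lamination has norm at most $CV$. For the same reason, so does its image under the finite earthquake.

\emph{Step 3: grafting.} Multiply the weights $w_j$ of both laminations by $\eps:=1/(2CV)$, and let $\Omega$ and $\Omega'$ be the domains given by (E2). Each consists of M\"obius copies of the gaps, together with one crescent for each leaf. The crescent is conformally the strip $\bbR\times(0,\eps w_j)$, glued to the adjacent gaps by hyperbolic arclength. Map $\Omega$ to $\Omega'$ by the earthquake on the gaps, and by an affine shear of total displacement $w_j$ on the $j$th strip. This map has dilatation $O(\eps^{-2})$. By (E3), the boundary map of the finite earthquake has a $K$-quasiconformal extension with $K\le C(\log M)^2$. Ideal points of strata are dense in the circle. Passing to a limit, we get a $K$-quasiconformal extension $H$ of $h$.

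\emph{Step 4: normalization.} Divide the circle into three equal arcs. Their images have length at least $M^{-C}$. By Mori's theorem, they have harmonic measure at least $e^{-CK}$ as seen from $H(0)$. So the hyperbolic distance $D$ from $0$ to $H(0)$ is $O(K+\log M)$. In the strip model $\{|y|<\pi/2\}$ of the disk, the shear $x+iy\mapsto x-D(1-2|y|/\pi)+iy$ fixes the boundary and moves points of the real axis by $D$. Its dilatation is $O(1+D^2)$. We postcompose $H$ with such a shear.
\end{proof}

\section{Blaschke Product Models of Invariant Curves}\label{sec:model}

From now on, $\rho\in\mathcal A_\delta$ with $\delta\le1/1200$, and constants $C$ may depend on $f$. The value of $\delta$ is fixed in Section \ref{sec:geometry}. For $r<1$, put $\phi_r(\zeta):=\phi(r\zeta)$ and $\Delta^r:=\phi_r(\bbD)$.

\begin{thm}[Slow degeneration]\label{slow}
Let $r=r(s):=\exp(-e^{-s})$ with $s\ge1$. Then $\phi_r$ extends to a $Cs^{12\delta}$-quasiconformal map $\Phi_s:\bbC\to\bbC$.
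\end{thm}

The surgery in the proof is due to Shishikura; see \cite{Zh1} and \cite[Section 3]{Y}.

\begin{proof}
We first reduce to the case in which every critical orbit that enters $\Delta_f$ does so at $0$. Only finitely many Fatou components $U\ne\Delta_f$ are visited by such orbits. Mark a point in each, and mark $0$ in $\Delta_f$. Modify $f$ on a compact subset of each $U$ to obtain a quasiregular map which preserves the marked points and is unbranched elsewhere in $U$. An orbit visits each $U$ at most once. So the new map is conjugate to a polynomial by a quasiconformal map that is conformal on $\Delta_f$. Replacing $f$ by this polynomial changes only the constant $C$.

Let $X$ map the exterior of $\bbD$ conformally onto the exterior of $\Delta^r$, fixing $\infty$. Let $\mathcal H$ be the union of $X^{-1}(\Delta_f\setminus\Delta^r)$ and its reflection in $\partial\bbD$. Extend $X$ quasiconformally to $\bbD$ so that it equals $\phi_r$ near $\bbD\setminus\mathcal H$. Define $\tilde f:=X^{-1}fX$ outside $\bbD$, and extend it by reflection. Then $\tilde f$ preserves $\mathcal H$ and is holomorphic there. It can fail to be holomorphic only at points that are mapped into $\mathcal H$. Pull back the standard conformal structure from $\mathcal H$ to its iterated preimages, and use the standard structure elsewhere. The result is bounded, symmetric and invariant. Straighten it by a symmetric map $\xi$ that fixes $0$ and $\infty$.

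The only pole of $F:=\xi\tilde f\xi^{-1}$ outside $\bbD$ is $\infty$, of order $d$, and $F$ has $d-1$ zeros there. So $F$ has the form \eqref{eq:blaschke}. The map $\chi:=\xi X^{-1}$ satisfies $\chi f=F\chi$ outside $\Delta^r$. It is conformal almost everywhere on the set $Z$ of points whose orbits never enter $\Delta^r$.

The map $h:=\chi\phi_r|_{\partial\bbD}$ conjugates the rotation to $F$. By reflection, it extends univalently to $\{r<|\zeta|<1/r\}$. Thus Theorem \ref{real} applies with $N=O(s)$ and $\log(NA)=O(s^\delta)$. Theorem \ref{extension} gives a $K$-quasiconformal extension $H$ of $h$ with $H(0)=0$ and $K=O(s^{6\delta})$.

Let $\kappa:=\chi^{-1}H\phi_r^{-1}$. This self-map of $\Delta^r$ fixes $0$ and every boundary point. Let $U$ be a component of the set of points that first enter $\Delta^r$ at time $k\ge0$. The covering $f^k:U\to\Delta^r$ is branched at most over $0$. So $\kappa$ lifts to a self-map $\kappa_U$ of $U$ which is the identity on $\partial U$. Since $F^k\chi\kappa_U=H\phi_r^{-1}f^k$, the map $\chi\kappa_U$ is $K$-quasiconformal.

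Replace $\chi$ by $\chi\kappa_U$ on these components, one at a time. The resulting maps are uniformly quasiconformal. Their limit $\hat\chi$ equals $\chi$ on $Z$, and hence is $K$-quasiconformal. Extend $H$ by reflection and take $\Phi_s:=\hat\chi^{-1}H$.
\end{proof}

Recall (see \cite{AVV}) that a $K$-quasiconformal map $\Phi$ of $\bbC$ satisfies
\begin{equation}\label{eq:eta}
\frac{|x-y|}{|x-z|}\le\lambda\quad\Longrightarrow\quad
\frac{|\Phi(x)-\Phi(y)|}{|\Phi(x)-\Phi(z)|}\le e^{CK}\max\{\lambda^K,\lambda^{1/K}\}.
\end{equation}

\begin{cor}\label{jordan}
The map $\phi$ extends to a homeomorphism $\overline\bbD\to\overline{\Delta_f}$, and $|\phi-\Phi_s|\le e^{-\sqrt s}$ on $\overline\bbD$ for large $s$. The curve $\partial\Delta_f$ contains a critical point.
\end{cor}

\begin{proof}
With $K:=Cs^{2/5}$, \eqref{eq:eta} gives
$$
e^{-CK}|x-y|^K\le|\Phi_s(x)-\Phi_s(y)|\le e^{CK}|x-y|^{1/K}\qquad\text{on }\overline\bbD.
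$$
By the upper bound, $|\phi_{r(s')}-\phi_{r(s)}|\le\exp(-s^{3/5}/C)$ for large $s$ and $s\le s'\le s+1$. Summation gives the continuous extension and the stated estimate. The lower bound then gives injectivity. Finally, $\rho$ is Diophantine. By a theorem of Ghys \cite{Gh}, a Jordan Siegel boundary of a rational map with Diophantine rotation number contains a critical point.
\end{proof}

Write $\Gamma:=\partial\Delta_f$ and $E:=\hat\bbC\setminus\overline{\Delta_f}$. Let $\Psi:\hat\bbC\setminus\overline\bbD\to E$ be a Riemann map fixing $\infty$. Besides the Euclidean metric, we use two others.
\begin{itemize}
\item The map $\phi$ identifies $\Gamma$ with $\bbR/\bbZ$. This gives the metric $|x-y|_\Int$, for which $f|_\Gamma$ is a rotation.
\item The map $z\mapsto\Psi(e^{-2\pi iz})$ identifies the closed upper half-plane modulo $\bbZ$ with $\bbC\setminus\Delta_f$. This gives the metric $|x-y|_\ext$, which we use at heights at most $1$. For points of $E$, the symbols $\Re$ and $\Im$ refer to this coordinate.
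\end{itemize}

\begin{prop}[Comparison of metrics]\label{compare}
Let $t$ be large and $K:=t^{300\delta}$. Let $\|\cdot\|$ and $\|\cdot\|'$ be two of the three metrics, both defined at $x,y,z$. If $\|x-z\|\ge e^{-t^2}$, $\lambda\ge e^{-t}$ and $\|x-y\|\le\lambda\|x-z\|$, then
$$
\|x-y\|'\le e^K\max\{\lambda^K,\lambda^{1/K}\}\,\|x-z\|'.
$$
If $e^{-2t}\le|x-y|_\Int\le e^{-t/2}$, then the other two distances from $x$ to $y$ lie between $\exp(-t^{3/2})$ and $\exp(-t^{1/2})$.
\end{prop}

\begin{proof}
Let $\Phi:=\Phi_s$ with $s=t^{12}$. Its dilatation is $O(t^{144\delta})$, and $|\phi-\Phi|\le e^{-t^6}$. Hence $\Phi^{-1}\phi$ is within $\tau:=e^{-t^5}$ of the identity on $\partial\bbD$.

Let $\iota:\hat\bbC\setminus\overline\bbD\to\Phi^{-1}(E)$ be the Riemann map for which $\log(\iota(\zeta)/\zeta)$ is finite and real at $\infty$. The real part of this function is $O(\tau)$. So its imaginary part $a(x)$ at $\zeta=e^{ix}$ has $L^2$ norm $O(\tau)$. On the other hand, $x+a(x)$ is within $O(\tau)$ of an increasing function. If $|a(x)|=b\gg\tau$, it follows that $|a|\ge b/2$ on an interval of length $b/3$. Thus $b^3=O(\tau^2)$, and $\iota(\zeta)/\zeta=1+O(\tau^{2/3})$ everywhere.

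The self-map $\beta:=\Psi^{-1}\Phi\iota$ of the exterior of $\bbD$ extends to $\bbC$ by reflection, with the same dilatation as $\Phi$. By \eqref{eq:eta}, $\Psi=\Phi\iota\beta^{-1}$ is within $e^{-t^4}$ of $\Phi\beta^{-1}$ on the region in question. So $\phi$, $\Psi$, $\Psi^{-1}\phi$ and their inverses are all within $e^{-t^3}$ of $O(t^{288\delta})$-quasiconformal maps of the plane that fix $0$. Both assertions now follow from \eqref{eq:eta}, as the errors are negligible at the given scales.
\end{proof}

\section{Conformal Geometry Near the Siegel Boundary}\label{sec:geometry}

\subsection{Pulling back along the boundary}

For $y\in\Gamma$, let $y_j:=(f|_\Gamma)^{-j}(y)$ and $y':=y_1$. A \emph{cut} is a point $v=f(c)$, where $c\in\Gamma$ is a critical point. There is at least one cut, and there are at most $d-1$.

Let $H(y,r):=\{z\in\overline E \mid |z-y|_\ext\le r\}$. We call $H(y,r)\cap\Gamma$ the \emph{base} of this half-disk. Fix $r_0$ so small that each $H_y:=H(y,r_0)$ contains at most one cut, and lies in a small Euclidean disk whose preimage component at $y'$ contains at most one critical point, and none off $\Gamma$. There is then a unique continuous branch
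$$
g_y:H_y\to\overline E
$$
of $f^{-1}$ such that $g_y(w)=w'$ on a short positively oriented arc of $\Gamma$ starting at $y$. It is injective and maps $H_y\cap E$ into $E$.

A point $w$ of the base is \emph{behind the cut $v$} if $v$ separates it, within the base, from the interior of this short arc. If $w$ is not behind a cut, then $g_y(w)=w'$. If $w$ is behind $v=f(c)$, then $g_y(w)\ne w'$, and so $g_y(w)\in E$. Indeed, equality at one such point would imply equality at all of them, by continuation. Then $g_y(H_y)$ would be a neighborhood of $c$ in $\overline E$. This is impossible, because points of $\Delta_f$ near $v$ have preimages in $E$ near $c$.

Write $G_y^k:=g_{y_{k-1}}\circ\cdots\circ g_{y_0}$ and $z_k:=G_y^k(z)$, where these are defined. The goal of this section is the following theorem.

\begin{thm}[Backward stability]\label{stable}
For each $\eps>0$ there is $r>0$ such that for all $y\in\Gamma$ and $k\ge0$, the map $G_y^k$ is defined on $H(y,r)$, and its image has Euclidean diameter less than $\eps$.
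\end{thm}

For bounded type, statements of this kind appear in \cite{Ya,WYZZ}. The idea of obtaining contraction from a critical point on the boundary goes back to \cite{Pe,Ya}.

Let $\omega(z,A)$ be the harmonic measure in $E$ of an arc $A\subset\Gamma$. For $z\in\Gamma$, we read it as the indicator function of $A$. For $z\in E$ near $\Gamma$,
\begin{equation}\label{eq:poisson}
\omega(z,A)\asymp\int_A\frac{\Im z}{|z-w|_\ext^2}\,|dw|_\ext.
\end{equation}
In particular, $\omega(z,A)\ge\beta$ forces $z$ to be within $C|A|_\ext/\beta$ of $A$, provided that this number is small.

\begin{lem}\label{schwarz}
Let $z\in E$ and an arc $A\subset\Gamma$ lie in $H(y,r)$, where $r\le r_0/2$. If $\omega(g_y(w),B)\ge b$ for all $w\in A$, then
$$
\omega(g_y(z),B)\ge(1-Cr^2)\,b\,\omega(z,A).
$$
\end{lem}

\begin{proof}
By the maximum principle, the left side is at least $b$ times the harmonic measure of $A$ in $H_y$. The Poisson kernels of the half-disk and of the half-cylinder are both of the form $\pi^{-1}\Im z\,(|z-w|_\ext^{-2}+O(1))$.
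\end{proof}

\subsection{Passing a critical point}

Fix a large level $n$. Put
$$
\ell:=\ell_n,\qquad Q:=Q_n,\qquad t:=\log(1/\ell),\qquad K:=t^{300\delta}.
$$
A quantity $L=L(n)\ge1$ is \emph{moderate} if $L\le\exp(K^p)$ for large $n$, where $p$ is universal. Constants, products and $K$th powers of moderate quantities are moderate. Only finitely many exponents $p$ occur below, and they do not depend on $f$ or $\delta$. We now fix $\delta$ so that $300\delta p\le1/4$ for all of them. Thus every moderate quantity that we meet is at most $\exp(t^{1/4})$.

Write $a\preceq b$ if $a\le Lb$ for a moderate $L$ independent of the points involved. Write $a\approx b$ if $a\preceq b\preceq a$. Let
$$
I(x,s):=\{w\in\Gamma \mid |w-x|_\Int\le s\ell\}
\qquad\text{and}\qquad\sigma(x):=|I(x,6)|_\ext.
$$
Proposition \ref{compare} applies at all scales that are within a moderate factor of the size of these arcs. There, a ratio of two distances from a common point that is moderate in one metric is moderate in the others. Also, for each moderate $L$ there is a moderate $L'$ such that a ratio below $1/L'$ in one metric is below $1/L$ in the others. Finally,
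\begin{equation}\label{eq:sum}
\sigma(y)\le e^{-\sqrt t}\qquad\text{and}\qquad\sum_{j\le3Q}\sigma(y_j)^2\le Ce^{-\sqrt t},
\end{equation}
since the arcs $I(y_j,6)$, $j\le3Q$, have bounded overlap.

\begin{lem}\label{height}
Let $v=f(c)$ be a cut, and let $w\in\Gamma$ satisfy $e^{-2t}\le|w-v|_\Int\le e^{-t/2}$. If $u\ne w'$ is a preimage of $w$ near $c$, then
$$
\Im u\approx|u-c|_\ext\approx|w'-c|_\ext.
$$
\end{lem}

\begin{proof}
Near $c$, the map $f-v$ is a power of a conformal coordinate. So $|u-c|\asymp|w'-c|\asymp|u-w'|$ in the Euclidean metric. This gives the second relation.

Suppose that $x\in\Gamma$ and $|x-u|\le|u-c|/L$. Then $|f(x)-w|\le C|w-v|/L$. Pass to the interior metric, apply the isometry $(f|_\Gamma)^{-1}$, and return to the Euclidean metric. For a suitable moderate $L$, we get $|x-w'|=o(|w'-c|)$. This contradicts $|u-w'|\asymp|w'-c|$. Hence $|u-c|\preceq\dist(u,\Gamma)$, and the first relation follows by another change of metric.
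\end{proof}

\begin{lem}\label{passage}
Let $\kappa:=1/(60d)$. There is a moderate $L_1$ with the following properties. Let $R\ge10$ be moderate, let $x,y\in\Gamma$ with $|x-y|_\Int\le R\ell$, and let $z\in E$ with $|z-y|_\ext\preceq\sigma(y)$.
\begin{enumerate}[i)]
\item If $I(x,2)$ contains a cut, then for $1/2\le s\le1$,
$$\omega(g_y(z),I(x',s+\kappa))\ge\omega(z,I(x,s))/L_1.$$
\item If $I(x,2)$ is behind a cut, then for a moderate $L(R)$,
$$\omega(g_y(z),I(y',\tfrac12))\ge\omega(z,I(x,1))/L(R).$$
\item If $I(y,1)$ contains a cut and $|z-y|_\ext\ge R\sigma(y)$, then
$$\omega(g_y(z),I(y',\tfrac12))\ge\sqrt R\;\omega(z,I(y,6))/L_1.$$
\end{enumerate}
\end{lem}

It is essential that $L_1$ depends neither on $R$ nor on the moderate bound for $|z-y|_\ext/\sigma(y)$. Likewise, $L(R)$ does not depend on that bound.

\begin{proof}
Let $v=f(c)$ be the cut. By \eqref{eq:sum}, the factor $1-Cr^2$ in Lemma \ref{schwarz} is at least $1/2$ throughout. So it suffices to estimate boundary values.

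i) Let $w\in I(x,s)$ and $B:=I(x',s+\kappa)$. If $w$ is not behind $v$, then $g_y(w)\in B$. Suppose that it is. For a suitable moderate $L$, the inequality $|w-v|_\Int\le\ell/L$ implies that $B\supset I(c,\kappa/2)$, and that $g_y(w)$ is closer to $c$ in the exterior metric than either end of $B$ is. Then $\omega(g_y(w),B)\ge1/C$. If instead $\ell/L\le|w-v|_\Int\le3\ell$, then Lemma \ref{height} gives
$$
\Im g_y(w)\approx|g_y(w)-c|_\ext\approx\sigma(x')\approx|B|_\ext.
$$
So $\omega(g_y(w),B)\approx1$ by \eqref{eq:poisson}.

ii) For $w\in I(x,1)$ we have $\ell\le|w-v|_\Int\le(R+1)\ell$, and also $|y-v|_\Int\le R\ell$. We apply Lemma \ref{height} and \eqref{eq:poisson} in the same way, with factors that now depend on $R$.

iii) In this part, all implied factors are independent of $R$. Put $\sigma:=\sigma(y)$ and $\sigma':=\sigma(y')$. Let $A$ be the arc of points $w$ behind $v$ with $R\sigma\le|w-v|_\ext\le2R\sigma$. Fix $w\in A$ and let $u:=g_y(w)$. Since $|w-v|_\Int\ge5\ell$, Lemma \ref{height} gives $\sigma'\preceq|u-c|_\ext$. We claim that
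\begin{equation}\label{eq:root}
|u-c|_\ext\preceq\sqrt R\,\sigma'.
\end{equation}

There are at least two branches of $f^{-1}$ on the interior of $H_y$ that send $v$ to $c$. Their images are disjoint subsets of $E$. By Proposition \ref{compare} and the local form of $f$, the preimages near $c$ of all points of a semicircle about $v$ have the same exterior distance from $c$, up to a moderate factor $L$. For the radii $\sigma$ and $|w-v|_\ext$, we may take this distance to be $\sigma'$ and $|u-c|_\ext$ respectively.

The radial segments between these two semicircles have extremal width at least $\pi/\log(2R)$. Their images under the two branches are disjoint families that cross the half-annulus
$$
\{\zeta\in E \mid L\sigma'<|\zeta-c|_\ext<|u-c|_\ext/L\}.
$$
If this half-annulus is empty, \eqref{eq:root} is clear. Otherwise, additivity of width gives
$$
\frac{2\pi}{\log(2R)}\le\frac{\pi}{\log\big(|u-c|_\ext/(L^2\sigma')\big)},
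$$
which is \eqref{eq:root}.

By Lemma \ref{height}, \eqref{eq:poisson} and \eqref{eq:root}, we have $R^{-1/2}\preceq\omega(u,I(y',\frac12))$. Next, every point of $A$ is within $4|z-y|_\ext$ of $z$, while $I(y,6)$ is at distance at least $|z-y|_\ext/2$. Hence $\omega(z,A)\ge R\,\omega(z,I(y,6))/C$. Now apply Lemma \ref{schwarz} to $A$.
\end{proof}

\subsection{Trapping regions}

\begin{lem}\label{transport}
There is a moderate $L_2$ such that the following holds for any moderate $R$ and $1/\beta$. Suppose that $|x-y|_\Int\le R\ell$, $z\in E$ and $\omega(z,I(x,\frac12))\ge\beta$. Let $k\le3Q$, and suppose that for no $j<k$ is $I(x_j,2)$ behind a cut in $H_{y_j}$. Then for $j\le k$, the point $z_j=G_y^j(z)$ is defined, and
$$
\omega(z_j,I(x_j,1))\ge\beta/L_2.
$$
\end{lem}

The hypothesis on cuts is automatic when $x=y$.

\begin{proof}
At most $30d$ of the arcs $I(x_j,2)$, $j<3Q$, contain a cut. At these times we use Lemma \ref{passage} i). Altogether, this enlarges the radius of the arc from $\ell/2$ to at most $\ell$, and loses at most a factor $L_1^{30d}$.

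At the other times, no point of the arc is behind a cut. So Lemma \ref{schwarz} applies with $b=1$ and some radius $r_j$. Let $L_2:=2L_1^{30d}$. As long as the asserted bound holds, \eqref{eq:poisson} allows us to take $r_j\preceq\sigma(y_j)$. Then $\sum r_j^2=o(1)$ by \eqref{eq:sum}, so the product of the factors $1-Cr_j^2$ is at least $1/2$. The lemma follows by induction on $j$.
\end{proof}

\begin{prop}[Trapping]\label{trap}
There is $\alpha\le1/(2L_2)$, with $1/\alpha$ moderate, such that the following holds. Suppose that $I(y,1)$ contains a cut, $z\in E$ and $\omega(z,I(y,6))\ge\alpha$. Then $z_j$ is defined and $|z_j-y_j|_\ext\preceq\sigma(y_j)$ for all $j\ge0$, and
\begin{equation}\label{eq:trap}
\omega(z_j,I(y_j,5))\ge2\alpha\qquad\text{for all}\quad j\ge Q.
\end{equation}
\end{prop}

\begin{proof}
Some $I(y_k,1)$ with $Q\le k\le2Q$ contains a cut, and the argument can be restarted from there. So it suffices to treat $j\le3Q$. Let $R:=(2L_1L_2)^2$.

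\emph{Case 1: $|z-y|_\ext\le R\sigma(y)$.} Let $x:=\Re z\in\Gamma$. There are moderate $R'$ and $1/\beta$, determined by $R$, such that $|x-y|_\Int\le R'\ell$ and $\omega(z,I(x,\frac12))\ge\beta$. Define $\alpha$ by
$$
2\alpha:=\frac{\beta}{L_2^2\,L(R')}.
$$
Let $k$ be the first time at which $I(x_k,2)$ is behind a cut, or $k=3Q$ if there is no earlier such time. For $j\le k$, Lemma \ref{transport} gives $\omega(z_j,I(x_j,1))\ge\beta/L_2$. For $k<j\le3Q$, Lemma \ref{passage} ii) followed by Lemma \ref{transport} gives $\omega(z_j,I(y_j,1))\ge2\alpha$.

If $|x-y|_\Int\le4\ell$, then $I(x_j,1)\subset I(y_j,5)$. Otherwise, the arc between $y$ and $I(x,2)$ is longer than $2\ell$, which forces $k<Q$. Either way, \eqref{eq:trap} holds.

\emph{Case 2: $|z-y|_\ext\ge R\sigma(y)$.} Since $1/\alpha$ is moderate, $|z-y|_\ext\preceq\sigma(y)$. Lemma \ref{passage} iii) gives $\omega(z_1,I(y_1,\frac12))\ge2L_2\alpha$. By Lemma \ref{transport}, $\omega(z_j,I(y_j,1))\ge2\alpha$ for $1\le j\le3Q$.

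In both cases, the bound on $|z_j-y_j|_\ext$ follows from \eqref{eq:poisson}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
Given $n$, choose $r$ so that $\omega(z,I(y,\frac12))\ge1/2$ for all $y\in\Gamma$ and $z\in H(y,r)$. For such $z\in E$, apply Lemma \ref{transport} with $x=y$ until $I(y_k,1)$ contains a cut, which happens for some $k<Q$. Then apply Proposition \ref{trap}. We get $|z_j-y_j|_\ext\preceq e^{-\sqrt t}$ for all $j$, and this extends to $z\in\Gamma$ by continuity. The bound tends to $0$ as $n\to\infty$.
\end{proof}

\section{Puzzle Partition}\label{sec:puzzle}

In this section and the next, $J_f$ is connected.

\subsection{Edges}

An \emph{edge} is an arc in $J_f$ that meets $\Gamma$ only at one of its endpoints, called its \emph{root}. Edges replace the bubble rays of \cite{Pe,Y}.

\begin{lem}\label{disjoint}
Edges with different roots are disjoint.
\end{lem}

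\begin{proof}
Otherwise, their union contains a crosscut of $E$. Together with an arc of $\Gamma$, it encloses a bounded subdomain of $E$, which lies in $K_f$ because $K_f$ is full. The interior points of that arc are then interior to $K_f$. This contradicts $\Gamma\subset J_f$.
\end{proof}

\begin{lem}\label{periodic}
There are arbitrarily small edges whose free endpoint is a repelling periodic point.
\end{lem}

\begin{proof}
Use the notation of Proposition \ref{trap}, and let $y$ be a cut. The Jordan domain $V:=\{z\in E \mid \omega(z,I(y,6))>\alpha\}$ shrinks to $y$ as $n\to\infty$. Choose $k\ge Q$ with $|y_k-y|_\Int<\ell/2$, and let $G:=G_y^k$. By \eqref{eq:trap} and continuity,
$$
G(\overline V\cap E)\subset V\qquad\text{and}\qquad G(\overline V)\subset V\cup I(y,\tfrac{11}2).
$$
If $w$ and $G(w)$ both lie on $\Gamma$, then $G(w)=w_k$. The map $w\mapsto w_k$ is a small nonzero rotation, so its orbits leave $I(y,6)$ in bounded time. Hence $G^m(\overline V)\subset V$ for some $m$. By the Schwarz lemma, the iterates of $G$ converge uniformly on $\overline V$ to an attracting fixed point $p\in V$. This is a repelling periodic point of $f$.

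The successive $G$-images of the short arc of $\Gamma$ from $y$ to $y_k=G(y)$, together with $p$, form a path in $J_f\cap\overline V$. It contains an edge ending at $p$.
\end{proof}

Let $\mathcal B$ be the B\"ottcher parametrization of $\bbC\setminus K_f$ by the upper half-plane modulo $\bbZ$, so that $f(\mathcal B(u))=\mathcal B(du)$. The \emph{external ray} of angle $\theta$ is the curve $s\mapsto\mathcal B(\theta+is)$, and we call $s$ the \emph{height}. Every repelling periodic point is the landing point of a ray \cite[Theorem 18.11]{Mi}.

Take a small edge from Lemma \ref{periodic}, with root $x_0$, together with a short tail of a ray that lands at its free endpoint. Apply the maps $G^j_{x_0}$. Theorem \ref{stable} gives the following.

\begin{cor}\label{family}
For each $\eps>0$ there are $b\in(0,1)$, a backward orbit $(x_j)_{j\ge0}$ in $\Gamma$, edges $e_j$ rooted at $x_j$, and rays $\mathcal R_j$ landing at their free endpoints, such that:
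\begin{enumerate}[i)]
\item the angles $\theta_j\in[0,1)$ of the rays satisfy $d\theta_{j+1}\equiv\theta_j \pmod 1$;
\item the union of $e_j$ and the part of $\mathcal R_j$ below height $bd^{-j}$ has diameter less than $\eps$.
\end{enumerate}
\end{cor}

By Lemma \ref{disjoint}, the curves $e_j\cup\mathcal R_j$ are pairwise disjoint. So the angles $\theta_j$ are in the same cyclic order as the points $x_j$.

\subsection{Small crosscuts}

The next argument uses length and area in the basin of infinity, in the spirit of the Pommerenke--Levin--Yoccoz inequality.

\begin{prop}\label{crosscut}
There are crosscuts of $E$ of arbitrarily small diameter whose intersection with $K_f$ consists of two edges with distinct roots.
\end{prop}

\begin{proof}
Fix $\eps$ and the family from Corollary \ref{family}. Let $Q:=Q_n$ with $n$ large, and consider the indices $Q\le j<BQ$, where $B:=2d+3$. A \emph{cell} is an interval $[kd^{-Q},(k+1)d^{-Q})$ with $k\in\bbZ$. Since the cyclic orders agree, there is $x_*\in\Gamma$ such that the positively oriented open arc $(x_i,x_j)$ omits $x_*$ whenever $\theta_i<\theta_j$.

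\emph{The angles occupy at most $2dQ$ cells.} By monotonicity, the first base $d$ digit of $\theta_j$ is determined by the position of $x_j$ relative to a set of at most $d$ points of $\Gamma$. The cell of $\theta_j$ is determined by the first digits of $\theta_j,\ldots,\theta_{j-Q+1}$. Hence it is determined by the position of $x_j$ relative to at most $dQ$ points.

\emph{Each cell contains at most $C$ of the angles.} If $\theta_i<\theta_j$ lie in one cell, then $\theta_{i-m}<\theta_{j-m}$ for $0\le m<Q$. So the first $Q$ images of $(x_i,x_j)$ omit $x_*$, and this arc has interior length at most $\ell_n$. The claim follows, since $BQ\le2Bq_{n+1}$.

Let $\lambda_j$ be the Euclidean length of $\mathcal R_j$ between the heights $bd^{-BQ}$ and $d^{-Q}$. Use the Cauchy--Schwarz inequality, and then the mean value inequality on the disks of radius $s/2$ about $\theta_j+is$. This gives
$$
\lambda_j^2\le CQ\int_0^{d^{-Q}}|\mathcal B'(\theta_j+is)|^2\,s\,ds
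\le CQ\operatorname{area}\mathcal B(S_j),
$$
where $S_j:=\{\theta+is \mid |\theta-\theta_j|\le d^{-Q},\ 0<s\le2d^{-Q}\}$. By the second claim, the boxes $S_j$ have bounded overlap. The area of the part of $\bbC\setminus K_f$ below height $2d^{-Q}$ tends to $0$. Therefore $\sum_j\lambda_j^2=o(Q)$.

For large $n$, it follows that more than $2dQ$ indices satisfy $\lambda_j<\eps$. By the first claim, two of them, say $i$ and $j$, have angles in the same cell. Join $\mathcal R_i$ to $\mathcal R_j$ by the equipotential arc over this cell at height $d^{-Q}$. By the mean value inequality again, its length is $o(1)$. This arc, the parts of the two rays below it, and the edges $e_i$ and $e_j$ form a crosscut of diameter less than $5\eps$.
\end{proof}

\subsection{Fibers}

Fix one family as in Corollary \ref{family}. For $i\ne j$, let $W_{ij}\subset\bbC\setminus\Delta_f$ be the closed \emph{wedge} bounded by $e_i\cup\mathcal R_i$, the positively oriented arc $[x_i,x_j]$, and $e_j\cup\mathcal R_j$. The sets $J_f\cap W_{ij}$ and $K_f\cap W_{ij}$ are continua. Indeed, the continua $J_f$ and $K_f$ meet $\partial W_{ij}$ in the connected set $e_i\cup[x_i,x_j]\cup e_j$.

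The roots $x_j$ are dense in $\Gamma$. So for each $z\in\bbC\setminus\Delta_f$, there is a unique point $\pi(z)\in\Gamma$ such that $z\in W_{ij}$ whenever $\pi(z)\in(x_i,x_j)$. The map $\pi$ is a continuous retraction onto $\Gamma$. The \emph{fiber} at $x\in\Gamma$ is
$$
X_x:=K_f\cap\pi^{-1}(x)=\bigcap_{x\in(x_i,x_j)}K_f\cap W_{ij}.
$$

\begin{lem}\label{fibers}
Each fiber is a continuum. Each edge lies in the fiber at its root. If $X_x=\{x\}$, then $J_f$ is locally connected at $x$.
\end{lem}

\begin{proof}
A fiber is a nested intersection of continua. By Lemma \ref{disjoint}, an edge rooted at $x\in(x_i,x_j)$ cannot leave $W_{ij}$. For an open arc $I\ni x$, the set $J_f\cap\pi^{-1}(I)$ is open in $J_f$. It is also connected, being an increasing union of sets $J_f\cap W_{ij}$. If $X_x=\{x\}$, these sets shrink to $x$ by compactness.
\end{proof}

\section{Spreading Local Connectivity}\label{sec:spread}

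Call $x\in\Gamma$ \emph{regular} if its forward orbit, including $x$ itself, contains no critical point. All but countably many points of $\Gamma$ are regular, and every point of $\Gamma$ has a regular iterate.

\begin{thm}[Triviality of fibers]\label{trivial}
If $x$ is regular, then $X_x=\{x\}$.
\end{thm}

\begin{proof}
Given $\eps$, let $r$ be as in Theorem \ref{stable}. A small crosscut $\gamma$ from Proposition \ref{crosscut} cuts off a small Jordan domain $U\subset E$, bounded by $\gamma$ and an open arc $I\subset\Gamma$. Choose $\gamma$ so that $\overline U\subset H(y,r)$ for all $y\in I$. Choose $k$ with $y:=f^k(x)\in I$, and let $G:=G_y^k$.

Since $x$ is regular, none of $y_0,\ldots,y_{k-1}$ is a cut. So there is an open arc $I'$, with $y\in I'\subset I$, along which $G$ agrees with a conformal local inverse of $f^k$ that preserves $\Gamma$. Hence $G$ maps $U\cup I'$ homeomorphically onto a relatively open subset of $\bbC\setminus\Delta_f$.

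Choose $i,j$ with $y\in(x_i,x_j)$ and $[x_i,x_j]\subset I'$. Let $Y:=K_f\cap W_{ij}$. By Lemma \ref{fibers}, $\pi$ maps $\gamma\cap K_f$ to the endpoints of $I$. So the continuum $Y$ avoids $\gamma$, and $Y\subset U\cup I'$.

The set $K_f$ is completely invariant. Therefore the boundary of $G(Y)$ relative to $K_f\setminus\Delta_f$ is contained in $G(e_i)\cup G(e_j)$. These two arcs are edges with roots other than $x$, so they are disjoint from $X_x$. Since $X_x$ is connected and contains $x\in G(Y)$, we get $X_x\subset G(Y)$. This set has diameter less than $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem A]
At regular points, apply Theorem \ref{trivial} and Lemma \ref{fibers}. For an arbitrary $x\in\Gamma$, choose $m$ so that $f^m(x)$ is regular. Let $O$ be a small connected open neighborhood of $f^m(x)$ in $J_f$. In local coordinates at $x$ and $f^m(x)$, the map $f^m$ has the form $\zeta\mapsto\zeta^D$. Under such a map, the preimage of a connected set that contains $0$ is connected. So the local preimage of $O$ is a small connected open neighborhood of $x$ in $J_f$.
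\end{proof}

\section{Nonexistence of Siegel Hedgehogs}\label{sec:hedgehog}

\begin{proof}[Proof of Theorem B]
A Siegel continuum $\hat\Delta$ lies in the component of $K_f$ that contains $\Delta_f$. This component is the filled Julia set of a polynomial-like restriction of $f$, whose domain is bounded by a low level curve of the Green function. By the Straightening Theorem \cite{DH}, the restriction is hybrid equivalent to a polynomial with connected Julia set. The rotation number is preserved. So we may assume that $J_f$ is connected.

Suppose that $\hat\Delta\ne\overline{\Delta_f}$, and let $S_0$ be a component of $\hat\Delta\setminus\overline{\Delta_f}$. Since $\hat\Delta$ is a continuum, $S_0$ accumulates at some $x\in\Gamma$. Choose $m$ so that $f^m(x)$ is regular. As $f$ is injective on $\hat\Delta$ and maps $\overline{\Delta_f}$ onto itself, $S:=f^m(S_0)$ is a connected subset of $K_f\setminus\overline{\Delta_f}$.

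By Theorem \ref{trivial}, the connected set $\pi(S)$ contains no regular point, so it is a single point. By continuity of $\pi$, this point is $f^m(x)$, which is regular. This is a contradiction.
\end{proof}

\begin{thebibliography}{WYZZ}

\bibitem[AVV]{AVV} G. Anderson, M. Vamanamurthy, M. Vuorinen, \emph{Conformal Invariants, Inequalities, and Quasiconformal Maps}, Wiley, 1997.

\bibitem[Ch]{Ch} D. Cheraghi, \emph{Topology of irrationally indifferent attractors}, arXiv:1706.02678.

\bibitem[DH]{DH} A. Douady, J. Hubbard, \emph{On the dynamics of polynomial-like mappings}, Ann. Sci. \'Ec. Norm. Sup\'er. 18 (1985).

\bibitem[DY]{DY} K. Drach, J. Yang, \emph{Rigidity of bounded-type Siegel polynomials}, arXiv:2511.21246.

\bibitem[DLi]{DLi} D. Dudko, W. R. Lim, \emph{Uniform bounds for bubbles of neutral quadratic polynomials}, arXiv:2609.15500.

\bibitem[DLZ]{DLZ} D. Dudko, Y. Luo, R. Zhang, \emph{Multicritical pseudo-Siegel bounds and the optimality of the Brjuno condition for all neutral polynomials}, arXiv:2610.37468.

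\bibitem[DL]{DL} D. Dudko, M. Lyubich, \emph{Uniform a priori bounds for neutral renormalization}, arXiv:2210.09280.

\bibitem[EM]{EM} D. Epstein, A. Marden, \emph{Convex hulls in hyperbolic space, a theorem of Sullivan, and measured pleated surfaces}, London Math. Soc. Lecture Note Ser. 111 (1987).

\bibitem[EMM]{EMM} D. Epstein, A. Marden, V. Markovic, \emph{Quasiconformal homeomorphisms and the convex hull boundary}, Ann. of Math. 159 (2004).

\bibitem[GHL]{GHL} F. Gardiner, J. Hu, N. Lakic, \emph{Earthquake curves}, Contemp. Math. 311 (2002).

\bibitem[Gh]{Gh} \'E. Ghys, \emph{Transformations holomorphes au voisinage d'une courbe de Jordan}, C. R. Acad. Sci. Paris 298 (1984).

\bibitem[He]{He} M. Herman, \emph{Conjugaison quasi sym\'etrique des hom\'eomorphismes analytiques du cercle \`a des rotations}, and \emph{Uniformit\'e de la distorsion de \'Swi\k atek pour les familles compactes de produits de Blaschke}, manuscripts.

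\bibitem[Mc]{Mc} C. McMullen, \emph{Complex earthquakes and Teichm\"uller theory}, J. Amer. Math. Soc. 11 (1998).

\bibitem[Mi]{Mi} J. Milnor, \emph{Dynamics in One Complex Variable}, 3rd ed., Princeton Univ. Press, 2006.

\bibitem[Pe]{Pe} C. L. Petersen, \emph{Local connectivity of some Julia sets containing a circle with an irrational rotation}, Acta Math. 177 (1996).

\bibitem[PZ]{PZ} C. L. Petersen, S. Zakeri, \emph{On the Julia set of a typical quadratic polynomial with a Siegel disk}, Ann. of Math. 159 (2004).

\bibitem[Sw]{Sw} G. \'Swi\k atek, \emph{Rational rotation numbers for maps of the circle}, Comm. Math. Phys. 119 (1988).

\bibitem[Th]{Th} W. Thurston, \emph{Earthquakes in two-dimensional hyperbolic geometry}, London Math. Soc. Lecture Note Ser. 112 (1986).

\bibitem[WYZZ]{WYZZ} S. Wang, F. Yang, G. Zhang, Y. Zhang, \emph{Local connectivity of Julia sets of some rational maps with Siegel disks}, arXiv:2106.07450.

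\bibitem[Ya]{Ya} M. Yampolsky, \emph{Complex bounds for renormalization of critical circle maps}, Ergodic Theory Dynam. Systems 19 (1999).

\bibitem[Y]{Y} J. Yang, \emph{Local connectivity of polynomial Julia sets at bounded type Siegel boundaries}, arXiv:2010.14003.

\bibitem[Zh1]{Zh1} G. Zhang, \emph{All bounded type Siegel disks of rational maps are quasi-disks}, Invent. Math. 185 (2011).

\bibitem[Zh2]{Zh2} G. Zhang, \emph{Polynomial Siegel disks are typically Jordan domains}, arXiv:1208.1881.

\end{thebibliography}

\end{document}
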